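\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\catC}{\mathscr{C}}
\newcommand{\catI}{\mathscr{I}}
\newcommand{\catM}{\mathscr{M}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Hig}{\mathfrak{M}}
\newcommand{\Gr}{\mathrm{Gr}}
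\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Tensor ideals of Coulomb categories and arc spaces of Higgs branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the thick tensor ideals in the convolution category of equivariant coherent sheaves on the Braverman-Finkelberg-Nakajima space of triples, for every connected reductive group and every representation. The Grothendieck ring of this category gives the $K$-theoretic Coulomb branch, but its ideals are governed by the Higgs branch. In particular, the Balmer spectrum for a quiver gauge theory is the homogeneous spectrum of the arc space of the Nakajima quiver variety.
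\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A connected complex reductive group $G$ and a representation $N$ determine a 4d $\mathcal{N}=2$ gauge theory, and with it two spaces of very different origin. The Higgs branch is the Hamiltonian reduction $\Hig := \mu^{-1}(0) \git G$ of $\M := N \oplus N^*$. The $K$-theoretic Coulomb branch is the spectrum of $K^{G_\cO}(\cR)$, where $\cR = \cR_{G,N}$ is the space of triples of \cite{BFN}. Cautis and Williams developed coherent sheaf theory on ind-geometric stacks \cite{CWig,CWtm} in order to study the category behind this ring, and showed that it is rigid under convolution \cite{CWcb}. Physically it is the category of line defects in the holomorphic-topological twist of the theory.

In this paper we determine when one such defect can be built from another by convolutions, cones, and summands. The answer is expressed in terms of arcs on the Higgs side. Thus a single monoidal category sees the Coulomb branch through its Grothendieck ring and the Higgs branch through its prime ideals.

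Let $F$ be any subtorus of the group $\C^\times \times \C^\times$ which rotates the loop and scales $N$. The main cases are the trivial subtorus and the full one. We set
$$ \Gamma := G_\cO \rtimes F, \qquad \catC := \Coh^{\Gamma}(\cR), \qquad \T := F \times \C^\times, $$
where the last $\C^\times$ scales $N^*$ and accounts for the cohomological grading. An \emph{ideal} of $\catC$ will mean a thick two-sided ideal.

Let $J \subset \M_\cO$ be the arc space of $\mu^{-1}(0)$. A subset of $J$ is \emph{saturated} if it contains every point of $J$ which is related to one of its points by the loop group $G_\cK$. It is \emph{Thomason} if it is a union of closed subsets, each cut out in $J$ by finitely many equations. In Definition~\ref{def:supp} we attach to each $\cF \in \catC$ a closed subset $\supp \cF \subset J$.

\begin{Theorem}\label{thm:main}
For any $G$ and $N$, the assignment $\catI \mapsto \bigcup_{\cF \in \catI} \supp \cF$ is an isomorphism from the poset of ideals of $\catC$ to the poset of saturated $\T$-stable Thomason subsets of $J$.
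\end{Theorem}

Let $\pi: J \to J_\infty \Hig$ be the projection to the arc space of the Higgs branch. By a quiver gauge theory we mean a pair $G = \prod_i GL(V_i)$, $N = \bigoplus_{i \to j} \mathrm{Hom}(V_i,V_j) \oplus \bigoplus_i \mathrm{Hom}(W_i,V_i)$ attached to a finite quiver, with loops and multiple edges allowed. In this case $\Hig$ is the affine Nakajima quiver variety.

\begin{Theorem}\label{thm:Higgs}
\leavevmode
\begin{enumerate}
\item For any $G$ and $N$, the only ideals of $\catC$ are $0$ and $\catC$ if and only if $\Hig$ is a point as a set. In particular, this holds for the derived coherent Satake category, where $N = 0$.
\item Suppose the closed $G$-orbits in $\mu^{-1}(0)$ have connected stabilizers. Then $\cF'$ lies in the ideal generated by $\cF$ if and only if $\pi(\supp \cF') \subset \pi(\supp \cF)$.
\item For a quiver gauge theory, ideals of $\catC$ correspond bijectively to $\T$-stable Thomason subsets of $J_\infty \Hig$. The Balmer spectrum $\Spc \catC$ is homeomorphic to the space of $\T$-homogeneous prime ideals of $\C[J_\infty \Hig]$.
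\end{enumerate}
\end{Theorem}

The hypothesis of (2) holds for $N = \mathfrak{g}$, where the stabilizers are Levi subgroups. It cannot be dropped (Example~\ref{ex:disconnected}), so in general the answer has to be given on $J$ as in Theorem~\ref{thm:main}. We identify the topology of $\Spc \catC$ with that of an arc space only in the quiver case. Already for $G = GL_1$ the ideals generated by 't Hooft lines detect arcs, and not merely points of $\Hig$ (Example~\ref{ex:abelian}).

\subsection{Technical overview}

The fiber of $\cR$ over the base point of the affine Grassmannian $\Gr$ is the derived self-intersection of $N_\cO$ in $N_\cK$. By Koszul duality, coherent sheaves on it are perfect modules over the coordinate ring of $\M_\cO$, and the thick subcategories of such modules are known. Our strategy is to reduce the whole problem to this fiber.

Two features of the situation make this possible. The first is rigidity, which lets us replace $\cF$ by the restriction of $\cF * \cF^\vee$ to a derived thickening of the base point. The second is special to infinite type. A given sheaf lives over a singular finite-type subscheme of $\Gr$, but $\Gr$ itself is formally smooth, so this thickening contracts to a point inside a larger subscheme (Lemma~\ref{lem:contract}). The tangent directions of $\Gr$ also impose the equation $\mu = 0$, and we show that they impose nothing else (Proposition~\ref{prop:fiber}).

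This reduction is not equivariant, and ind-coherent sheaves do not satisfy descent along $G_\cO$-torsors \cite[Sec. 1.1]{CWig}. What remains true is that membership of a coherent sheaf in an ideal can be tested after forgetting equivariance (Lemma~\ref{lem:descent}). Finally, convolution on the right can only shrink supports, while convolution on the left moves them by Hecke modifications. This produces the saturation condition. Theorem~\ref{thm:Higgs} then comes down to questions about lifting arcs along a GIT quotient, which we treat in Section~\ref{sec:arcs}.

\subsection{Relations to existing literature}

We take from \cite{CWig,CWtm} the functorialities of coherent sheaves, and from \cite{CWcb} the rigidity of convolution. We do not use the Koszul-perverse t-structure of \cite{CWcb}. The Balmer spectrum \cite{Bal} was extended to noncommutative monoidal categories in \cite{BKS,NVY}. The classification criteria of \cite{NVY} concern Noetherian spaces, so they do not apply here.

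The closest antecedent of our results is Niu's computation of the self-extensions of the unit of $\catC$ \cite{Niu}. The answer is the classical BRST reduction of the arc space of $\M$, and in particular the way $\Gr$ imposes the moment map equation is already visible there. That Higgs branches should be recoverable from such algebras of local operators is a theme of \cite{BR} in four dimensions and of \cite{CCG,KN} in three. We are not aware of an earlier classification of the ideals of $\catC$ for nonabelian $G$. Example~\ref{ex:disconnected} shows that in general they are not all detected by functions on $J_\infty \Hig$.

Our supports are a relative form of the singular supports of \cite{AG}, whose behavior under convolution in finite type is studied in \cite{BNP,CD}. The models for the classification are the thick subcategory theorem of Hopkins, Neeman, and Thomason \cite{Tho} and Stevenson's theorem on complete intersections \cite{Ste}. Arc spaces of GIT quotients are studied from the point of view of invariant theory in \cite{LSS}.

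\section{Conventions}\label{sec:conv}

We work over $\C$, and follow \cite{CWig} for sheaf theory.

\begin{itemize}
\item We write $\cO = \C[[t]]$, $\cK = \C((t))$, and $\Gr = G_\cK/G_\cO$. The latter is a classical, formally smooth, ind-projective ind-scheme \cite[Sec. 9]{GR}. We do not pass to its reduced locus. The letter $S$ always denotes a classical closed subscheme of $\Gr$ of finite type.

\item Fiber products and functors are derived. Thus $\cR = N_\cO \times_{N_\cK} (G_\cK \times^{G_\cO} N_\cO)$. We write $\cR_U := \cR \times_{\Gr} U$, so that $\Coh(\cR) = \colim_S \Coh(\cR_S)$. For $g \in G(\cK)$ we write $\iota_g: \cR_g \to \cR$ for the fiber over $gG_\cO$, and we set $\iota := \iota_1$.

\item We identify the dual of $N_\cK$ with $N^*_\cK$ by the residue pairing $\langle -,- \rangle$. Points of $\M_\cO$ are written $p = (x,y)$, and $\Gamma$ acts on $y$ dually to its action on $N_\cK/N_\cO$. The subscheme $J$ is cut out by the functions $\mu_\xi(p) := \langle \xi x, y \rangle$ for $\xi \in \mathfrak{g}(\cK)$.

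\item A closed subset of an affine scheme is \emph{finitely defined} if it is cut out by finitely many equations. A subset of $\M_\cO$ is \emph{standard} if it is closed, finitely defined, and stable under $G_\cO$ and $\T$. Any finite set of functions on $\M_\cO$ generates a finite-dimensional representation of $G_\cO \rtimes \T$. Hence the intersection of all translates of a finitely defined closed subset is standard.

\item Stability of a subset under a group is tested on points over all algebraically closed fields $k \supset \C$. The \emph{saturation} $\Sat Z$ of $Z \subset \M_\cO$ has $k$-points $\M_\cO(k) \cap G(k((t))) Z(k)$. Since $\C$ is uncountable and $\C[\M_\cO]$ is countably generated, $\C$-points are dense in every closed subset of $\M_\cO$.

\item We write $\thick(-)$ for the thick subcategory generated by a collection of objects, and $\langle \cF \rangle$ for the ideal generated by $\cF$. A proper ideal $\mathscr{P}$ is prime if $\catI * \catI' \subset \mathscr{P}$ implies that one of the ideals $\catI$, $\catI'$ lies in $\mathscr{P}$. The space $\Spc \catC$ of primes has the sets $\{\mathscr{P} \mid \cF \notin \mathscr{P}\}$ as a basis of closed subsets.
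\end{itemize}

\section{Supports}\label{sec:supports}

In this section we define supports and compute them for sheaves on a single fiber of $\cR \to \Gr$ (Proposition~\ref{prop:fiber}). We then show that, up to convolution on the right, every object of $\catC$ can be traded for a sheaf on the fiber over the base point (Proposition~\ref{prop:reduction}).

\subsection{Convolution}

Set $X := N_\cO/\Gamma$ and $Y := N_\cK/(G_\cK \rtimes F)$. Then
$$ \cR/\Gamma = X \times_Y X, \qquad \cR = N_\cO \times_Y X, \qquad \cR_1 = N_\cO \times_{N_\cK} N_\cO. $$
Convolution is defined by pulling back along the diagonal of the middle factor and then projecting this factor out \cite{CWtm,CWcb}. The same construction gives $\catM := \Coh(\cR)$ a right action of $\catC$ and a left action of $\Coh(\cR_1)$, and these commute by base change. Let $q: \cR \to \cR/\Gamma$ be the quotient map and $\delta := \iota_* \cO_{N_\cO}$ the pullback of the unit. Then $q^* \cF \cong \delta * \cF$ for $\cF \in \catC$, and $\iota_* \cH \cong \cH * \delta$ for $\cH \in \Coh(\cR_1)$.

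A finite-dimensional representation $V$ of $\Gamma$ defines an object of $\catC$ by tensoring with the unit. Convolving with it on the left is tensoring with $V$. Convolving with it on the right is tensoring with the associated vector bundle on $\Gr$.

When $F$ is the full torus, $\catC$ is rigid by \cite[Thm. 1.2]{CWcb}. The general case follows from this one. Indeed, let $f$ be the map from $\cR/\Gamma$ to the quotient of $\cR$ by the full group, which is a torsor under a torus $A$. Any $\cF \in \catC$ is the derived fiber at the identity of the $\C[A]$-module $f^*f_* \cF \in \Ind(\catC)$. Here and below we identify ind-coherent sheaves with ind-objects by \cite[Sec. 5.5]{CWig}. Since $\cF$ is compact, it lies in the thick subcategory generated by the image of the monoidal functor $f^*$, and so it has both duals.

\subsection{Cohomological operators}\label{sec:operators}

Let $B$ be a classical affine scheme of finite type, $W$ a finite-dimensional vector space, and $D = B \times_W 0$ the derived zero locus of a map $s: B \to W$. The group $\Omega W := 0 \times_W 0$ acts on $D$, and $\Coh(\Omega W) \cong \Perf(\Sym(W[-2]))$. Hence each $n \in \cO(B) \otimes W$ defines a natural operator $\chi(n): \cE \to \cE[2]$ on $\Coh(D)$. These are the classical operators of Gulliksen and Eisenbud, and have the following standard properties \cite[Sec. 5]{AG}.
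\begin{enumerate}
\item[(O1)] They commute with finite pushforward and with pullback of finite Tor-dimension in $B$. If $\phi: \cO_B \otimes W \to \cO_B \otimes W'$ is linear, then pushforward to the zero locus of $\phi s$ takes $\chi(n)$ to $\chi(\phi n)$.
\item[(O2)] If $B$ is smooth and $v$ is a vector field on it, then $\chi(v(s)) = 0$.
\item[(O3)] If $B$ is smooth and $W = \A^1$, then $\chi := \chi(1)$ is nilpotent on $\cE$ only if $\cE$ is perfect.
\end{enumerate}
We will allow $B$ to have factors $N_\cO$ and $W$ to be $N_\cK$ or a quotient of it by a lattice. This is harmless, since every object and morphism comes from a finite-dimensional approximation, by flat pullback in $B$ and by pushforward in $W$.

A \emph{chart} will mean an affine scheme $U$ of finite type with a map $\gamma: U \to G_\cK$. Every $S$ has a finite open cover by charts. Over a chart, $\cR_U$ is the derived zero locus of
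$$ U \times N_\cO \times N_\cO \to N_\cK, \qquad (u,x,x') \mapsto \gamma(u) x' - x. $$
Eliminating $x$ presents it as the derived zero locus of
\begin{equation}\label{eq:chart}
U \times N_\cO \to N_\cK/N_\cO, \qquad (u,x') \mapsto \gamma(u)x'.
\end{equation}
In particular $\chi(n) = 0$ if $n$ takes values in $N_\cO$. Eliminating $x'$ shows likewise that $\chi(n) = 0$ if $n$ takes values in $\gamma N_\cO$. Regard $n$ as the function $\langle n, y \rangle$ of $y$. Then multiplication by functions and the operators $\chi(n)$ together give an action on $\Coh(\cR_U)$ of the coordinate ring of the classical scheme
\begin{equation}\label{eq:ZU}
\M_U := \{ (u,p) \in U \times \M_\cO \mid \gamma(u)^{-1} p \in \M_\cO \},
\end{equation}
where linear functions of $y$ have degree two.

Let $P$ be $\C[\M_\cO]$ with this grading and zero differential, and let $P_g$ be its quotient $\C[\M_\cO \cap g\M_\cO]$. Since $\cR_g \cong (N_\cO \cap gN_\cO) \times \Omega\big(N_\cK/(N_\cO + gN_\cO)\big)$, linear Koszul duality \cite{MR,AG} gives an equivalence
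\begin{equation}\label{eq:Koszul}
\Coh(\cR_g) \cong \Perf(P_g).
\end{equation}
It takes $\cO_{N_\cO \cap gN_\cO}$ to $P_g$, and for $g = 1$ it also holds $\Gamma$-equivariantly. We write $|\cH| \subset \M_\cO \cap g\M_\cO$ for the support of $\cH \in \Coh(\cR_g)$ as a perfect module. It is closed, conical, and finitely defined.

Through the left action of $\Coh(\cR_1)$, the ring $P$ acts on every object of $\catM$. In a chart this is the action obtained from the projection $(u,p) \mapsto p$ of \eqref{eq:ZU}, because the groupoid $\cR_1$ acts on \eqref{eq:chart} through $\Omega(N_\cK/N_\cO)$. Symmetrically, right convolution with $K \in \Coh^\Gamma(\cR_1)$ is given in a chart by the action of $\cR_1$ on the variable $x'$. A homogeneous $a \in P$, acting on $(\cE * K)|_U$ through $K$, therefore acts up to sign as the function $a(\gamma(u)^{-1}p)$.

\begin{Definition}\label{def:supp}
The \emph{support} $\supp \cE \subset \M_\cO$ of $\cE \in \catM$ is the vanishing locus of the kernel of $P \to \mathrm{Ext}^*_\catM(\cE,\cE)$. For $\cF \in \catC$ we set $\supp \cF := \supp q^*\cF$.
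\end{Definition}

The support of an object of $\catC$ is stable under $G_\cO$ and $\T$. For $\cE \in \catM$, write $[\cE] := \thick(\cE * \catC)$ for the thick right submodule it generates. Since the action of $P$ commutes with that of $\catC$, we have
\begin{equation}\label{eq:monotone}
\cE' \in [\cE] \implies \supp \cE' \subset \supp \cE.
\end{equation}

\subsection{Sheaves on a fiber}

\begin{Proposition}\label{prop:fiber}
Let $g \in G(\cK)$ and $\cH \in \Coh(\cR_g)$. Then $\supp \iota_{g*}\cH \supset |\cH| \cap J$, with equality if $g = 1$.
\end{Proposition}

\begin{Proposition}\label{prop:thick}
Let $\cH, \cH' \in \Coh(\cR_1)$. If $|\cH'| \cap J \subset |\cH|$, then $\iota_*\cH' \in \thick(\iota_*\cH)$.
\end{Proposition}

\begin{Lemma}\label{lem:mu}
Each $\mu_\xi$ acts by zero on $\delta$.
\end{Lemma}
\begin{proof}
Take the chart $U = \Spec \C[\epsilon]/\epsilon^2$ with $\gamma = 1 + \epsilon\xi$. By \eqref{eq:chart}, $\cR_U$ is the derived zero locus of
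$$ \A^1 \times N_\cO \to \A^1 \times N_\cK/N_\cO, \qquad (\epsilon,x') \mapsto (\epsilon^2, \epsilon \xi x'). $$
Applying (O2) to $\partial_\epsilon$ gives $2\epsilon\,\chi(1,0) + \chi(0,\xi x') = 0$. On the structure sheaf of $\{0\} \times N_\cO$ the first term vanishes and the second is $\mu_\xi$. The pushforward of this sheaf to $\cR$ is $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fiber}]
If $g = 1$ then $\iota_*\cH \in \thick(\delta)$ by \eqref{eq:Koszul}, so $\supp \iota_*\cH \subset |\cH| \cap J$ by Lemma~\ref{lem:mu}. For the other inclusion, let $g$ be arbitrary and let $p = (x,y)$ be a $\C$-point of $|\cH| \cap J$. Suppose $a \in P$ has degree $2d$ and kills $\iota_{g*}\cH$. We must show that $a(p) = 0$.

The element $a$ already kills the pushforward of $\cH$ to some $\cR_S$. Choose an open chart $U \subset S$ and $u_0 \in U$ with $\gamma(u_0) = g$, and use the presentation \eqref{eq:chart}. We pull back to the fiber $x' = g^{-1}x$, and then push forward along the linear form $y: N_\cK/N_\cO \to \A^1$. The result is a coherent sheaf on the derived zero locus of the function
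$$ w: U \to \A^1, \qquad w(u) = \langle \gamma(u) g^{-1} x, y \rangle. $$
By base change it is the pushforward of a sheaf $\cH_p$ on $\{u_0\} \times \Omega\A^1$. By (O1) it is killed by $a(p)\chi^d$.

Let us identify $\cH_p$. Write $gN_\cO = (N_\cO \cap gN_\cO) \oplus L$, and note that $y$ vanishes on $L$ since $p \in g\M_\cO$. The map from the fiber $x' = g^{-1}x$ of $\cR_g$ to $\cR_g$ is the product of $\Omega L \to 0$ and the inclusion of $\{x\} \times \Omega(N_\cK/(N_\cO + gN_\cO))$. Thus under Koszul duality
$$ \cH_p \cong \cO(\Omega L) \otimes \big( \cH \otimes_{P_g} \C[\chi] \big), $$
where $P_g \to \C[\chi]$ sends $b$ of degree $2e$ to $b(p)\chi^e$. As $p \in |\cH|$, this $\C[\chi]$-module is not torsion, so it has a nonzero free summand. In other words, a shift of the residue field of $u_0$ is a summand of $\cH_p$.

We have $w(u_0) = \langle x,y \rangle = 0$ since $x$ and $y$ are regular. Along any tangent vector at $u_0$ we can write $\gamma = (1+\epsilon\xi)g$, and the derivative of $w$ is then $\mu_\xi(p) = 0$. So $w$ lies in the square of the maximal ideal of $u_0$. Embed $U$ in some $\A^n$, and extend $w$ to a function $\tilde{w}$ which again vanishes to second order at $u_0$. Pushing forward once more, we find that $a(p)\chi^d$ kills the residue field of $u_0$ on the derived hypersurface $\tilde{w} = 0$. This hypersurface is not smooth at $u_0$, so the residue field is not perfect. Hence $a(p) = 0$ by (O3).
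\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:thick}]
The complement of $|\cH|$ is quasi-compact, so there are finitely many $\mu_{\xi_1}, \dotsc, \mu_{\xi_r}$ whose common zeros on $|\cH'|$ lie in $|\cH|$. Let $\cH''$ be obtained from $\cH'$ by taking the cone of each $\mu_{\xi_i}$ in turn. Then $|\cH''| \subset |\cH|$. Both modules are defined over a finitely generated polynomial subalgebra of $P$, so $\cH'' \in \thick(\cH)$ by the thick subcategory theorem for graded Noetherian rings \cite[Sec. 8]{BIK}.

On the other hand, an object lies in the thick subcategory generated by the cone of any nilpotent graded endomorphism. By Lemma~\ref{lem:mu} each $\mu_\xi$ is nilpotent on every object of $\thick(\delta)$. Hence $\iota_*\cH' \in \thick(\iota_*\cH'') \subset \thick(\iota_*\cH)$.
\end{proof}

\subsection{Reduction to the base point}

\begin{Proposition}\label{prop:reduction}
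For every $\cF \in \catC$ there exists $\cH \in \Coh(\cR_1)$ such that $[q^*\cF] = [\iota_*\cH]$.
\end{Proposition}

In the next two lemmas we identify an object of $\Coh(\cR_S)$ with its pushforward to $\cR$.

\begin{Lemma}\label{lem:perf}
If $\cE \in \Coh(\cR_S)$ and $Q \in \Perf(S)$, then $\cE \otimes Q \in [\cE]$.
\end{Lemma}
\begin{proof}
The preimage of $S$ in $G_\cK$ is affine. It is the limit of the induced torsors over $S$ under the groups $G(\cO/t^m)$, so these torsors are affine for large $m$ \cite[Prop. C.6]{TT}. Thus $S$ is affine over $BG(\cO/t^m)$. In characteristic zero, quasi-coherent sheaves on this classifying stack are compactly generated by finite-dimensional representations. Hence $\Perf(S)$ is thickly generated by the associated vector bundles. Tensoring with any of these is a right convolution.
\end{proof}

Suppose $S$ contains the base point. Choose generators $z_1, \dotsc, z_n$ of its maximal ideal on an affine neighborhood, and let $T$ be their derived zero locus. Then $\cO_T \in \Perf(S)$ and $\cO_T^\vee \cong \cO_T[-n]$.

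\begin{Lemma}\label{lem:contract}
For any $\cE \in \Coh(\cR_S)$, the object $\cE \otimes \cO_T$ of $\catM$ is in the essential image of $\iota_*$.
\end{Lemma}
\begin{proof}
We claim that $T \to \Gr$ is homotopic to the constant map. The formal completion of $S$ at the base point is the colimit of its classical infinitesimal neighborhoods, also as a derived ind-scheme \cite[Sec. 6]{GR}. Since $T$ is truncated, $T \to S$ factors through one of these neighborhoods, say $S'$. The functions $z_i$ embed $S'$ in the formal disc $\widehat{\A}^n$. Since $\Gr$ is formally smooth, $S' \to \Gr$ extends to a map $\widehat{\A}^n \to \Gr$. But $T \to \widehat{\A}^n$ factors through the origin by the definition of $T$, which proves the claim.

It follows that $\cR_T \cong T \times \cR_1$, and that $\cR_T \to \cR$ is the projection to $\cR_1$ followed by $\iota$. The pullback of $\cE$ to $\cR_T$ is coherent, since $T \to S$ has finite Tor-dimension. So is its pushforward $\cH$ to $\cR_1$, and $\iota_*\cH \cong \cE \otimes \cO_T$ by the projection formula.
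\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
Let $\cE := q^*(\cF * \cF^\vee)$, and let $c: \delta \to \cE$ be the pullback of the coevaluation. Choose $S$ so that $\cE$ and $c$ are defined on $\cR_S$, and let $T$ be as above. The restriction of $\cO_T^\vee \to \cO_S$ to the base point has a section, hence so does $\delta \otimes \cO_T^\vee \to \delta$. Thus $c$ factors through $\cE \otimes \cO_T^\vee$. By Lemma~\ref{lem:contract} this object has the form $\iota_*\cH$, and by Lemma~\ref{lem:perf} it lies in $[\cE] \subset [q^*\cF]$.

Conversely, $c * \cF: q^*\cF \to \cE * \cF$ is a split monomorphism by the duality axioms. It factors through $\iota_*\cH * \cF$, so $q^*\cF \in [\iota_*\cH]$.
\end{proof}

\begin{Corollary}\label{cor:standard}
For every $\cF \in \catC$ there is a standard $Z \subset \M_\cO$ with $\supp \cF = Z \cap J$.
\end{Corollary}
\begin{proof}
With $\cH$ as in Proposition~\ref{prop:reduction}, we have $\supp \cF = |\cH| \cap J$ by \eqref{eq:monotone} and Proposition~\ref{prop:fiber}. Take $Z$ to be the intersection of the translates of $|\cH|$ under $G_\cO \rtimes \T$.
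\end{proof}

\section{Ideals}\label{sec:ideals}

We now prove Theorem~\ref{thm:main}. There are two steps: an object is determined by its support as far as ideals are concerned (Proposition~\ref{prop:generation}), and the support of a principal ideal is the saturation of the support of a generator (Proposition~\ref{prop:Hecke}).

\subsection{Descent}

\begin{Proposition}\label{prop:generation}
If $\cF, \cF' \in \catC$ and $\supp \cF' \subset \supp \cF$, then $\cF' \in \langle \cF \rangle$.
\end{Proposition}

\begin{Lemma}\label{lem:descent}
Let $\catI$ be an ideal and $\cF \in \catC$. If $q^*\cF \in \thick(q^*\catI)$, then $\cF \in \catI$.
\end{Lemma}
\begin{proof}
The map $q$ is flat and affine. So $q^*: \Ind(\catC) \to \Ind(\catM)$ has the continuous right adjoint $q_*$ \cite[Sec. 5.6]{CWig}, and $q_*q^*\cG \cong \C[\Gamma] \otimes \cG$ for $\cG \in \catC$. Since $\catI$ is stable under tensoring with representations, the hypothesis implies that $\C[\Gamma] \otimes \cF \in \Ind(\catI)$. We work from now on in $\Ind(\catC/\catI)$, where this object is zero.

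Set $\Gamma_m := G(\cO/t^m) \rtimes F$, so that $\C[\Gamma] = \colim \C[\Gamma_m]$. Since $\cF$ is compact, the unit map $\cF \to \C[\Gamma_m] \otimes \cF$ vanishes for some $m$. As $\C[\Gamma_m]$ is an algebra, this forces $\C[\Gamma_m] \otimes \cF = 0$. The algebraic group $\Gamma_m$ has finite cohomological dimension. Hence its trivial representation has a finite resolution by injectives, and these are summands of direct sums of copies of $\C[\Gamma_m]$. Tensoring this resolution with $\cF$ shows that $\cF = 0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generation}]
Choose $\cH$ and $\cH'$ for $\cF$ and $\cF'$ by Proposition~\ref{prop:reduction}. Then $|\cH'| \cap J \subset |\cH|$ by \eqref{eq:monotone} and Proposition~\ref{prop:fiber}. Proposition~\ref{prop:thick} gives
$$ q^*\cF' \in [\iota_*\cH'] \subset [\iota_*\cH] = [q^*\cF] \subset \thick(q^*\langle \cF \rangle), $$
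and we conclude by Lemma~\ref{lem:descent}.
\end{proof}

\subsection{Hecke modifications}

Let $Z \subset \M_\cO$ be standard. It is cut out by a finite-dimensional graded $\Gamma$-subrepresentation of $P$. By \eqref{eq:Koszul}, the associated Koszul complex defines an object $K_Z \in \Coh^\Gamma(\cR_1)$ with $|K_Z| = Z$. We denote its pushforward to $\catC$ in the same way. By Proposition~\ref{prop:fiber} we have $\supp K_Z = Z \cap J$.

Given $S \subset \Gr$, let $Z_S \subset \M_\cO$ be the image of
$$ \{ (gG_\cO, p) \in S \times \M_\cO \mid g^{-1}p \in Z \}. $$
This set is closed and is pulled back from $S \times \M(\cO/t^m)$ for some $m$. Since $S$ is proper, $Z_S$ is closed and finitely defined. Clearly
\begin{equation}\label{eq:Sat}
\Sat Z = \bigcup_S Z_S.
\end{equation}

\begin{Proposition}\label{prop:Hecke}
For $\cF \in \catC$, the union of the supports of the objects of $\langle \cF \rangle$ is $\Sat(\supp \cF)$.
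\end{Proposition}
\begin{proof}
By Corollary~\ref{cor:standard} and Proposition~\ref{prop:generation} we may assume $\cF = K_Z$. The equation $\mu = 0$ is preserved by the loop group, so $\Sat(\supp K_Z) = \Sat Z \cap J$.

The ideal $\langle K_Z \rangle$ is thickly generated by the objects $\cG * K_Z * \cG'$. For one inclusion it therefore suffices, by \eqref{eq:monotone}, to show that $\supp(\cG * K_Z) \subset Z_S$ whenever $q^*\cG$ is defined on $\cR_S$. Let $b \in P$ be homogeneous and vanish on $Z_S$, and let $U \subset S$ be an open chart. By Section~\ref{sec:operators}, the restriction of $q^*\cG * K_Z$ to $\cR_U$ is killed by the functions $a(\gamma(u)^{-1}p)$ on $\M_U$, where $a$ runs over the annihilator of the $P$-module $K_Z$. The function $b$ vanishes on their common zero locus, so it acts nilpotently over $U$. An endomorphism which is nilpotent on each member of a finite open cover is nilpotent, by Mayer-Vietoris. Hence $b$ vanishes on $\supp(\cG * K_Z)$.

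For the other inclusion, let $g = t^\lambda$ for a coweight $\lambda$, and let $S$ be the reduced closure of its $G_\cO$-orbit. Let $\cG \in \catC$ be the structure sheaf of the classical locus of $\cR_S$. This locus is flat over the open orbit, and its fiber at $g$ is $N_\cO \cap gN_\cO$. Since $S$ is smooth at $g$, the residue field $\cO_g$ is perfect on $S$, and
$$ q^*(\cG * K_Z) \otimes \cO_g \cong \iota_{g*}(P_g \otimes_P K_Z), $$
where $P \to P_g$ is pullback along $p \mapsto g^{-1}p$. By Lemma~\ref{lem:perf}, \eqref{eq:monotone}, and Proposition~\ref{prop:fiber}, we obtain $\supp(\cG * K_Z) \supset t^\lambda Z \cap J$. Both $Z$ and $\supp(\cG * K_Z)$ are $G_\cO$-stable. By the Cartan decomposition, these supports cover $\Sat Z \cap J$ as $\lambda$ varies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\supp \catI$ for the union of the supports of the objects of an ideal $\catI$. It is $\T$-stable and Thomason by Corollary~\ref{cor:standard}, and saturated by Proposition~\ref{prop:Hecke}.

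Suppose $\supp \cF' \subset \supp \catI$. Supports are constructible in $J$, and the constructible topology is compact. So $\supp \cF'$ is covered by the supports of finitely many objects of $\catI$, hence by the support of their direct sum. Proposition~\ref{prop:generation} then shows that $\cF' \in \catI$. Thus $\catI' \subset \catI$ if and only if $\supp \catI' \subset \supp \catI$.

Finally, let $\Theta \subset J$ be saturated, $\T$-stable, and Thomason. Given $p \in \Theta$, its generic translate under the connected group $G_\cO \rtimes \T$ also lies in $\Theta$. It therefore lies in $Z' \cap J \subset \Theta$ for some finitely defined closed $Z' \subset \M_\cO$. The intersection $Z$ of the translates of $Z'$ is standard and contains $p$. So $\Theta$ is a union of sets $Z \cap J$ with $Z$ standard. By Proposition~\ref{prop:Hecke}, the corresponding objects $K_Z$ generate an ideal with support $\Theta$.
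\end{proof}

\section{Arc spaces of Higgs branches}\label{sec:arcs}

It remains to compare saturated subsets with subsets of $J_\infty \Hig$. Set $V := \M \git G$, which contains $\Hig$ as a closed subscheme, and write $\pi$ also for the map $\M_\cO \to J_\infty V$. We use the theorem of Steinberg and Springer that, over a perfect field of dimension $\leq 1$, every homogeneous space under a connected linear group has a rational point \cite[Sec. III.2]{Ser}. Here a field has dimension $\leq 1$ if its finite extensions have trivial Brauer group, as is the case for $k((t))$.

\subsection{Fibers}

\begin{Lemma}\label{lem:fibers}
Let $Z \subset \M_\cO$ be standard and $a \in Z(k)$.
\begin{enumerate}
\item There exists $c \in Z(k)$ with $\pi(c) = \pi(a)$ whose $G$-orbit over $k((t))$ is closed. If $\pi(a) \in J_\infty \Hig$, then $c \in J$.
\item If $c$ has connected stabilizer, then every $b \in \M_\cO(k)$ with $\pi(b) = \pi(a)$ lies in $\Sat Z$.
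\end{enumerate}
\end{Lemma}
\begin{proof}
Let $K = k((t))$. By Kempf's rational form of the Hilbert-Mumford theorem \cite[Cor. 4.3]{Kem}, some cocharacter defined over $K$ degenerates $a$ to a point with closed orbit. Write it as $h \lambda h^{-1}$, with $\lambda$ defined over $\C$ and $h \in G(K)$. By the Iwasawa decomposition $h = h_0 u$, where $h_0 \in G(k[[t]])$ and $u$ lies in the parabolic subgroup defined by $\lambda$. Then $c := \lim_{s \to 0} \lambda(s) h_0^{-1} a$ exists and has closed orbit. It is the $\lambda$-invariant component of $h_0^{-1}a$, and it lies in $Z$ since $Z$ is closed and $G_\cO$-stable. The last claim of (1) holds since the closed orbit over a point of $\Hig$ is contained in $\mu^{-1}(0)$.

For (2), apply the same construction to $b$. After translating $b$ by $G(k[[t]])$, we obtain a constant cocharacter $\nu$ such that $d := \lim_{s \to 0} \nu(s) b$ has closed orbit. The elements of $G$ taking $d$ to $c$ form a torsor over $K$ under the stabilizer of $c$. So $c = gd$ for some $g \in G(K)$. Now $g\,\nu(t^n)\, b$ converges $t$-adically to $c$ as $n \to \infty$. Since $Z$ is finitely defined, it lies in $Z$ for large $n$.
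\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Higgs}(1) and (2)]
Under the hypothesis of (2), Corollary~\ref{cor:standard} and Lemma~\ref{lem:fibers} give $\Sat(\supp \cF) = J \cap \pi^{-1}\pi(\supp \cF)$. So (2) follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:Hecke}.

If $\Hig$ is a point, the only closed orbit in $\mu^{-1}(0)$ is the origin. A nonzero object has nonempty support, so by (2) it generates $\catC$. Otherwise, choose a nonconstant invariant $f$ on $\M$, homogeneous in $x$ and in $y$, which does not vanish identically on $\mu^{-1}(0)$. The set of $p \in J$ such that $f(p)$ vanishes at $t = 0$ is saturated, $\T$-stable, Thomason, nonempty, and proper. It defines a nontrivial ideal by Theorem~\ref{thm:main}.
\end{proof}

\subsection{Quiver varieties}

We now assume that $(G,N)$ is a quiver gauge theory. Following \cite{CB}, we view $\M$ as a space of representations of a doubled quiver with one extra vertex, at which the dimension is one. A change of basis at this vertex acts as a central element of $G$. Closed orbits correspond to semisimple representations \cite{LP}, and their stabilizers are products of general linear groups. So Lemma~\ref{lem:fibers} gives
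\begin{equation}\label{eq:fibers}
\Sat Z = \pi^{-1}\pi(Z)
\end{equation}
for every standard $Z \subset \M_\cO$.

\begin{Proposition}\label{prop:closed}
The map $\pi: \M_\cO \to J_\infty V$ is surjective. If $Z$ is standard, then $\pi(Z)$ is closed and finitely defined.
\end{Proposition}

To prove closedness we need to lift families of arcs. Let $L$ be a complete, algebraically closed, nontrivially valued nonarchimedean field whose valuation ring $R$ contains $\C$. We write $R\langle s \rangle \subset L\langle s \rangle$ for the rings of power series whose coefficients tend to zero.

\begin{Lemma}\label{lem:order}
Let $A$ be $k[[t]]$ or $R\langle s \rangle$, and let $K$ be its fraction field. Every $\alpha \in V(A)$ lifts to a semisimple representation $E$ over $K$. The $A$-algebra $\mathcal{A} \subset \mathrm{End}_K(E)$ generated by the arrows and the vertex idempotents is contained in a finitely generated $A$-module.
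\end{Lemma}
\begin{proof}
The field $K$ has dimension $\leq 1$ in the second case as well. Indeed, a finite extension of $K$ is the fraction field of a smooth affinoid $L$-algebra $A'$ of dimension one. Its Brauer group is that of $A'$, since the residue fields of $A'$ are algebraically closed. This group is zero because $H^2_{\text{\'et}}(\Spec A', \mu_n) = 0$, by the Artin-Grothendieck vanishing theorem for affinoids \cite[Sec. 7]{BM}.

The closed orbit over $\alpha$ therefore has a $K$-point $E$. Traces of elements of $\mathcal{A}$ lie in $A$, since traces of paths are invariant functions. The algebra $K\mathcal{A}$ is semisimple and of characteristic zero, so the trace form of $E$ is nondegenerate on it. Choose a $K$-basis of $K\mathcal{A}$ inside $\mathcal{A}$. Then $\mathcal{A}$ lies in the $A$-span of the dual basis.
\end{proof}

\begin{Lemma}\label{lem:lift}
For every $\alpha \in V(R[[t]])$ and every $m$ there exists $b \in \M(R[t])$ with $\pi(b) \equiv \alpha \bmod t^m$.
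\end{Lemma}
\begin{proof}
The congruence is a finite system of polynomial equations $f_i = 0$ over $L$ in the coefficients of $b$ modulo $t^m$. It suffices to solve it in every polydisc of radius greater than one. Indeed, if there were no solution in the unit polydisc, the $f_i$ would generate the unit ideal of the Tate algebra. We could then write $1 = \sum f_i g_i + h$ with polynomials $g_i$ and $h$, where $h$ has Gauss norm less than one. This would exclude solutions in a slightly larger polydisc.

Fix $\rho \in L$ and a real number $\eta$ with $0 < |\rho|, \eta < 1$. Substituting $t = \rho s$ turns $\alpha$ into a point of $V(R\langle s \rangle)$. Let $E = \bigoplus E_i$ and $\mathcal{A}$ be as in Lemma~\ref{lem:order}. Give $K$ the Gauss absolute value, and let $\|\cdot\|_0$ be the maximum norm for a basis of $E$ adapted to the $E_i$. By the lemma, $\|v\| := \sup_{u \in \mathcal{A}} \|uv\|_0$ is an equivalent norm. With respect to it the arrows have norm at most one and $s$ is an isometry. The same basis generates an $\mathcal{A}$-stable, finitely generated $L\langle s \rangle$-lattice $\Lambda = \bigoplus \Lambda_i$. Each $\Lambda_i$ is free, since $L\langle s \rangle$ is a principal ideal domain.

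The finite-dimensional normed space $\Lambda_i/s\Lambda_i$ has bases which are arbitrarily close to orthonormal. So we can lift a basis of it to elements $e_j \in \Lambda_i$ satisfying $\|e_j\| \leq 1$ and
$$ \Big\| \sum_j c_j e_j + s v \Big\| \geq \eta \max_j |c_j| \qquad \text{for all } c_j \in L, \ v \in \Lambda_i. $$
Any $v \in \Lambda_i$ can then be written as $\sum c_j e_j + s v'$ with $|c_j|$ and $\|v'\|$ at most $\eta^{-1}\|v\|$. Iterating, if $\|v\| \leq 1$ then the coefficient of $s^r e_j$ in its $s$-adic expansion has absolute value at most $\eta^{-r-1}$.

The matrices of the arrows in these bases of the $\Lambda_i \otimes L[[s]]$ define $b \in \M(L[[t]])$ with $\pi(b) = \alpha$. The coefficient of $t^r$ in $b$ is bounded by $\eta^{-r-1}|\rho|^{-r}$. Letting $\eta$ and $|\rho|$ tend to one gives the required solutions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:closed}]
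Lemma~\ref{lem:order} for $A = k[[t]]$ shows that $E$ contains a lattice stable under $\mathcal{A}$, so $\pi$ is surjective.

Recall that images and preimages of pro-constructible sets under maps of affine schemes are pro-constructible. By \eqref{eq:fibers}, $\Sat Z$ is pro-constructible, hence compact in the constructible topology. By \eqref{eq:Sat} it is then equal to some $Z_S$, so it is closed and finitely defined. Both $C := \pi(Z)$ and its complement $\pi(\M_\cO \smallsetminus \Sat Z)$ are pro-constructible, so $C$ is constructible. In particular, whether an arc lies in $C$ depends only on its reduction modulo $t^m$ for some $m$.

Suppose $C$ is not closed. Then there is a map from the spectrum of a valuation ring which takes the generic point into $C$ and the closed point out of it. The preimage of $C$ is a finite Boolean combination of sets $\{f = 0\}$. For a nonzero nonunit $f$, the smallest prime containing $f$ is an immediate specialization of the prime $\bigcap_n (f^n)$. So some immediate specialization also leads from $C$ to its complement, and we may assume that the valuation has rank one. After an extension we obtain $R \subset L$ as above and $\alpha \in V(R[[t]])$, whose generic point lies in $C$ and whose closed point does not.

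Take $b$ as in Lemma~\ref{lem:lift}. By the choice of $m$ and \eqref{eq:fibers}, the generic point of $b$ lies in $\Sat Z$ and its closed point does not. This contradicts the closedness of $\Sat Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Higgs}(3)]
Let $Z$ be standard. By Lemma~\ref{lem:fibers}(1) we have $\pi(Z \cap J) = \pi(Z) \cap J_\infty \Hig$. By Proposition~\ref{prop:closed} this set is closed and finitely defined, and $J \to J_\infty \Hig$ is surjective. Together with \eqref{eq:fibers}, this shows that $\pi^{-1}$ identifies the $\T$-stable Thomason subsets of $J_\infty \Hig$ with the saturated $\T$-stable Thomason subsets of $J$. The first claim now follows from Theorem~\ref{thm:main}.

Equivalently, ideals correspond to Thomason subsets of the spectral space $\Sigma$ of $\T$-homogeneous primes of $\C[J_\infty \Hig]$. Every $\cF$ is a summand of $\cF * \cF^\vee * \cF$, so $\catI * \catI'$ generates $\catI \cap \catI'$. The prime ideals are therefore the meet-prime elements of the lattice of ideals. Thomason subsets are the open subsets of the Hochster dual of $\Sigma$, which is sober. So the map
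$$ \Sigma \to \Spc \catC, \qquad \mathfrak{p} \mapsto \{ \cF \mid \mathfrak{p} \notin \pi(\supp \cF) \} $$
is a bijection. The basic closed subsets of $\Spc \catC$ correspond to the sets $\pi(\supp \cF)$. These are exactly the finitely defined closed subsets of $\Sigma$, since any such subset is obtained from some $K_Z$. Hence the map is a homeomorphism.
\end{proof}

\subsection{Examples}

\begin{Example}\label{ex:abelian}
Let $G = GL_1$ act on $N = \C^n$ with weight one. Then $\Hig$ is the variety of square-zero $n \times n$ matrices of rank at most one, and $\pi(x,y) = x \otimes y$. Let $\mathcal{P}_m \in \catC$ be the 't Hooft line of charge $m$, that is, the structure sheaf of $N_\cO \cap t^m N_\cO$ over the point $t^m \in \Gr$. Its support is $J \cap t^m\M_\cO$ by Proposition~\ref{prop:fiber} and Corollary~\ref{cor:standard}, where $t^m$ acts as an element of the loop group. The image of this set consists of the arcs in $\Hig$ which vanish to order at least $|m|$. For $n \geq 2$ we obtain
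$$ \catC \supsetneq \langle \mathcal{P}_1 \rangle = \langle \mathcal{P}_{-1} \rangle \supsetneq \langle \mathcal{P}_2 \rangle = \langle \mathcal{P}_{-2} \rangle \supsetneq \cdots, $$
although the arcs involved are all centered at the origin of $\Hig$ once $m \neq 0$. For $n = 1$ the Higgs branch is a point, and every $\mathcal{P}_m$ generates $\catC$.
\end{Example}

\begin{Example}\label{ex:disconnected}
Let $GL_1$ instead act on $\C^2$ with weight two. The Higgs branch is unchanged, but its nonzero points now have stabilizer $\{\pm 1\}$. The saturation of $\{x \equiv 0 \bmod t\}$ is its union with $\{y \equiv 0 \bmod t^2\}$. It contains the point $((t,0),(0,1))$ of $J$ but not the point $((1,0),(0,t))$, although these have the same image in $J_\infty \Hig$. The corresponding ideal is therefore not defined by any subset of $J_\infty \Hig$.
\end{Example}

\begin{thebibliography}{CWtm}

\bibitem[AG]{AG} D. Arinkin and D. Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. \textbf{21} (2015).

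\bibitem[Bal]{Bal} P. Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. \textbf{588} (2005).

\bibitem[BR]{BR} C. Beem and L. Rastelli, \emph{Vertex operator algebras, Higgs branches, and modular differential equations}, J. High Energy Phys. (2018), no. 8.

\bibitem[BNP]{BNP} D. Ben-Zvi, D. Nadler, and A. Preygel, \emph{A spectral incarnation of affine character sheaves}, Compos. Math. \textbf{153} (2017).

\bibitem[BIK]{BIK} D. Benson, S. Iyengar, and H. Krause, \emph{Stratifying triangulated categories}, J. Topol. \textbf{4} (2011).

\bibitem[BM]{BM} B. Bhatt and A. Mathew, \emph{The arc-topology}, Duke Math. J. \textbf{170} (2021).

\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg, and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal{N}=4$ gauge theories, II}, Adv. Theor. Math. Phys. \textbf{22} (2018).

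\bibitem[BKS]{BKS} A. B. Buan, H. Krause, and \O. Solberg, \emph{Support varieties: an ideal approach}, Homology Homotopy Appl. \textbf{9} (2007).

\bibitem[CWcb]{CWcb} S. Cautis and H. Williams, \emph{Canonical bases for Coulomb branches of 4d $\mathcal{N}=2$ gauge theories}, arXiv:2306.03023.

\bibitem[CWig]{CWig} S. Cautis and H. Williams, \emph{Ind-geometric stacks}, arXiv preprint (2023).

\bibitem[CWtm]{CWtm} S. Cautis and H. Williams, \emph{Tamely presented morphisms and coherent pullback}, arXiv preprint (2023).

\bibitem[CD]{CD} H. Chen and G. Dhillon, \emph{A Langlands dual realization of coherent sheaves on the nilpotent cone}, arXiv:2310.10539.

\bibitem[CCG]{CCG} K. Costello, T. Creutzig, and D. Gaiotto, \emph{Higgs and Coulomb branches from vertex operator algebras}, arXiv:1811.03958.

\bibitem[CB]{CB} W. Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compos. Math. \textbf{126} (2001).

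\bibitem[GR]{GR} D. Gaitsgory and N. Rozenblyum, \emph{DG indschemes}, Contemp. Math. \textbf{610} (2014).

\bibitem[KN]{KN} T. Karabela and W. Niu, \emph{Higgs branches in the Omega-background via the category of line operators}, arXiv:2511.14943.

\bibitem[Kem]{Kem} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).

\bibitem[LP]{LP} L. Le Bruyn and C. Procesi, \emph{Semisimple representations of quivers}, Trans. Amer. Math. Soc. \textbf{317} (1990).

\bibitem[LSS]{LSS} A. Linshaw, G. Schwarz, and B. Song, \emph{Jet schemes and invariant theory}, arXiv:1112.6230.

\bibitem[MR]{MR} I. Mirkovi\'c and S. Riche, \emph{Linear Koszul duality}, Compos. Math. \textbf{146} (2010).

\bibitem[NVY]{NVY} D. Nakano, K. Vashaw, and M. Yakimov, \emph{Noncommutative tensor triangular geometry}, arXiv:1909.04304.

\bibitem[Niu]{Niu} W. Niu, \emph{Local operators of 4d $\mathcal{N}=2$ gauge theories from the affine Grassmannian}, arXiv:2112.12164.

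\bibitem[Ser]{Ser} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[Ste]{Ste} G. Stevenson, \emph{Subcategories of singularity categories via tensor actions}, Compos. Math. \textbf{150} (2014).

\bibitem[Tho]{Tho} R. W. Thomason, \emph{The classification of triangulated subcategories}, Compos. Math. \textbf{105} (1997).

\bibitem[TT]{TT} R. W. Thomason and T. Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift, Vol. III, Birkh\"auser, 1990.

\end{thebibliography}

\end{document}
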